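\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\rd{{\rm d}}\def\eps{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PD}{PD}

\title{On a contact sphere with arbitrary exact fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for every $n\ge 3$, there is a single contact structure on $S^{2n-1}$ whose exact fillings realize every finitely presented group as their fundamental group and contain every $2n$-dimensional Liouville domain. Consequently, their intersection pairings have unbounded rank in all degrees from $1$ to $2n-1$, and every even unimodular form occurs as a summand. The main tool is a Liouville structure on the product of a Liouville domain with a closed surface, whose contact boundary depends only on the boundary of the domain.
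\end{abstract}
\maketitle

\section{Introduction}
How much a contact manifold knows about its exact fillings has been a central question since the work of Gromov \cite{Gr} and Eliashberg--Floer--McDuff \cite{McD}, by which every exact filling of the standard sphere is diffeomorphic to a ball. Their theorem was extended to simply connected subcritically fillable manifolds by Barth, Geiges and Zehmisch \cite{BGZ}. For flexibly fillable manifolds, under assumptions on the first Chern class, Lazarev \cite{La1} showed that the boundary determines the cohomology of flexible fillings, and Zhou \cite{Zh1} that it determines the cohomology and the intersection form of exact fillings.

Uniqueness fails in general. In dimension $3$, Baykur and Van Horn-Morris \cite{BV} found contact manifolds with arbitrarily large Stein fillings. In higher dimensions, Oba \cite{Oba} and Zhou \cite{Zh2} found contact manifolds with infinitely many Weinstein fillings, and Lazarev \cite{La2} found contact spheres with any finite number of them. Arbitrary fundamental groups were realized by Akhmedov and Ozbagci \cite{AO} with a boundary that depends on the group, and by Geiges and Zehmisch \cite{GZ} with a fixed boundary but with strong fillings. In this paper, we show that even a contact sphere may impose no restriction on the fundamental group of an exact filling, nor on the Liouville domains that it contains.

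\begin{theorem}\label{thm:main}
For every $n\ge 3$, there is a contact structure $\xi_u$ on $S^{2n-1}$ with the following properties.
\begin{enumerate}
\item Every finitely presented group is the fundamental group of an exact filling of $(S^{2n-1},\xi_u)$.
\item Every closed contact $(2n-1)$-manifold admits an exact cobordism to $(S^{2n-1},\xi_u)$. In particular, every $2n$-dimensional Liouville domain is an exact subdomain of an exact filling of $(S^{2n-1},\xi_u)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Neither statement can hold for Weinstein fillings or Weinstein cobordisms. For $n\ge3$, a Weinstein cobordism is built from its convex end by handles of index at least $3$. If that end is a sphere, the cobordism is simply connected and has $c_1=0$. Our fillings have $c_1\neq0$, and we do not control their diffeomorphism types. We make no claim about flexibly fillable manifolds.
\end{remark}

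The idea of the proof is as follows. If a Liouville domain $V$ is the fiber of a fibration over a surface with boundary, then $V$ appears in the boundary of the total space. Over a closed surface only $\partial V$ appears, but the usual symplectic form is no longer exact. We obtain an exact form by writing a positive function on $V$ as a sum of Poisson brackets, and placing each bracket on its own handle of the surface. The number of brackets is bounded in terms of the dimension, so one surface serves for all $V$. We may then vary $V$, the monodromy and the singular fibers without changing the boundary. The Euler class of the surface obstructs passing to a sphere by Weinstein handles. We cancel it with a Liouville handle whose core has codimension two.

\subsection{Products with closed surfaces}
The basic construction is the following.

\begin{theorem}\label{thm:product}
Let $\Gamma$ be a closed contact manifold of dimension $2m-1\ge1$, and $\Sigma$ a closed oriented surface of genus at least $4m+3$. There is a contact structure on $\Gamma\times\Sigma$ such that, for every exact filling $V$ of $\Gamma$, the product $V\times\Sigma$ is an exact filling of $\Gamma\times \Sigma$.
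\end{theorem}

The Liouville form is a fat connection in the sense of Weinstein \cite{We}, and the boundary is a contact fiber bundle \cite{Le} modeled on Bourgeois's construction \cite{Bo}. The use of commutators on a base of positive genus to vary a filling goes back to \cite{BV,Zh2}. Liouville domains with homology above the middle dimension were first constructed in \cite{McD}, see also \cite{MNW}.

\subsection{Intersection forms}
In contrast with \cite{Zh1}, we have the following.

\begin{corollary}\label{cor:form}
Let $n\ge3$.
\begin{enumerate}
\item For every $b$, there is an exact filling $X$ of $(S^{2n-1},\xi_u)$ such that the intersection pairing $H_j(X;\Q)\otimes H_{2n-j}(X;\Q)\to\Q$ has rank at least $b$ for all $1\le j\le 2n-1$.
\item Every even unimodular $(-1)^n$-symmetric form is an orthogonal summand of the intersection form of an exact filling of $(S^{2n-1},\xi_u)$.
\end{enumerate}
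\end{corollary}

\subsection{The exact cobordism order}
We write $Y\preceq Y'$ if there is an exact cobordism with concave end $Y$ and convex end $Y'$. Finite collections have upper bounds by Lazarev \cite{La2} and Conway--Etnyre \cite{CoE}, and Moreno and Zhou \cite[Question 7.46]{MZ} asked whether there is a greatest element. Theorem \ref{thm:main} provides one on the sphere, and it follows that the underlying manifold can be prescribed.

\begin{corollary}\label{cor:order}
Let $Y$ be a closed connected manifold of dimension at least $5$ that carries a contact structure with an exact filling $W$. Then $Y$ carries a contact structure that is a greatest element for $\preceq$, and whose exact fillings realize $\pi_1(W)*G$ for every finitely presented group $G$.
\end{corollary}

\subsection*{Organization of the paper}
We collect the results that we quote in \S\ref{s2}. Theorem \ref{thm:product} is proved in \S\ref{s3}. In \S\ref{s4}, we study Dehn twists modulo commutators and prove a version of Theorem \ref{thm:main} for products with a surface. We pass to the sphere in \S\ref{s5} and prove the corollaries in \S\ref{s6}.

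\section{Preliminaries on cobordisms and fibrations}\label{s2}
\subsection{Conventions}
Contact manifolds are closed and co-oriented. An exact filling is a Liouville domain $(V,\lambda)$ with the given contact boundary. On the end of the completion $\widehat V$ we write $\lambda=r\alpha$, and we freely multiply Liouville forms by positive constants.

We write $\Mod(V)$ for the group of isotopy classes of compactly supported diffeomorphisms $\phi$ of $\widehat V$ such that $\phi^*\lambda-\lambda$ has a compactly supported primitive. This group is invariant under Liouville homotopies, and an exact embedding $V\subset V'$ induces a homomorphism $\Mod(V)\to\Mod(V')$. For a surface with connected boundary, it is the usual mapping class group.

For a connected manifold $X$ with connected boundary, let $\bar\pi(X)$ be the quotient of $\pi_1(X)$ by the normal closure of the image of $\pi_1(\partial X)$.

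\begin{definition}
A connected contact manifold $Y$ is \emph{universal} if
\begin{enumerate}
\item[(U1)] $Y'\preceq Y$ for every contact manifold $Y'$ of the same dimension;
\item[(U2)] every finitely presented group is $\bar\pi(X)$ for a connected exact filling $X$ of $Y$.
\end{enumerate}
\end{definition}

Theorem \ref{thm:main} says that $S^{2n-1}$ carries a universal contact structure. Note that $S^1$ satisfies (U1), as we can attach $1$-handles to any union of circles.

\begin{lemma}\label{lem:inherit}
Let $C$ be a connected exact cobordism from a universal manifold $Y$ to a connected manifold $Y'$. If $\pi_1(Y')$ normally generates $\pi_1(C)$, then $Y'$ is universal. In particular, universality is preserved by such Weinstein cobordisms of dimension at least $4$, and by taking connected sums of copies of $Y$.
\end{lemma}
\begin{proof}
Property (U1) follows from transitivity, and $\bar\pi(X\cup C)=\bar\pi(X)$ by van Kampen's theorem. A Weinstein cobordism of dimension at least $4$ is built from its convex end by handles of index at least $2$, so it satisfies the hypothesis. For connected sums, take the boundary connected sum of $Y\times[0,1]$ with copies of a filling with trivial $\bar\pi$.
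\end{proof}

\subsection{Weinstein cobordisms and open books}
\begin{theorem}[{\cite{La2}; \cite{EH} for (1) in dimension $3$}]\label{thm:Laz}\leavevmode
\begin{enumerate}
\item Every contact manifold of dimension at least $3$ admits a Weinstein cobordism to a connected Weinstein fillable one.
\item Two Weinstein cobordisms with the same concave end become Weinstein homotopic after attaching further Weinstein cobordisms to their convex ends.
\item For $n\ge3$, some contact structure on $S^{2n-1}$ has two Weinstein fillings that are not homotopy equivalent.
\end{enumerate}
\end{theorem}

The fillings in (3) are homotopy equivalent to wedges of $n$-spheres, so their Euler characteristics differ.

A \emph{dual disk} for a Lagrangian sphere $L\subset V$ is a Lagrangian disk with Legendrian boundary in $\partial V$ that meets $L$ transversely in one point. An open book is \emph{strongly Weinstein} if all of its pages are Weinstein, with birth-death critical points allowed.

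\begin{theorem}[\cite{GP,BHH}]\label{thm:BHH}\leavevmode
\begin{enumerate}
\item Every Weinstein domain $W^{2n}$, $n\ge2$, is Weinstein homotopic to the total space of a Weinstein Lefschetz fibration over the disk, in the sense of \cite{BHH}. If the fiber is $V$ and the vanishing cycles are $L_1,\ldots,L_s$, then $\partial W$ is supported by the strongly Weinstein open book $(V,\tau_{L_1}\cdots\tau_{L_s})$, and $\chi(W)=\chi(V)+(-1)^ns$.
\item Any two strongly Weinstein open books supporting the same contact manifold are related by positive stabilizations and destabilizations, conjugations, and Weinstein homotopies.
\end{enumerate}
\end{theorem}

In such a fibration all smooth fibers are Weinstein, and the Liouville form is the standard radial form near each critical point. Hence each $L_i$ is a regular Lagrangian, and a generic cotangent fiber of $L_i$ extends under the Liouville flow to a dual disk. The sphere created by a stabilization also has a dual disk, namely the cocore of the new handle.

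\begin{theorem}[\cite{CPP}]\label{thm:CPP}
A formal isocontact embedding of codimension two, from a closed contact manifold to a contact manifold of dimension at least $5$, is formally isotopic to an isocontact embedding.
\end{theorem}

The next lemma is due to Bowden, Crowley and Stipsicz \cite{BCS}. Let $\mathcal B$ be a point or $S^2$, equipped with a stable complex vector bundle. A $\mathcal B$-structure on a manifold is a map to $\mathcal B$ together with an identification of the stable tangent bundle with the pullback of that bundle.

\begin{lemma}\label{lem:surgery}
Let $Y$ be a connected contact manifold of dimension $2n-1\ge5$, with a $\mathcal B$-structure inducing its stable complex structure. Suppose that $Y$ is $\mathcal B$-bordant to $Y'$ and that $Y'\to\mathcal B$ is $(n-1)$-connected. Then there is a Weinstein cobordism from $Y$ to a contact structure on $Y'$ with the given stable complex structure.
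\end{lemma}
\begin{proof}
After surgery, the bordism $P$ has an $n$-connected map to $\mathcal B$. Then $(P,Y')$ is $(n-1)$-connected, so by Wall's theorem $P$ is obtained from $Y$ by attaching handles of index at most $n$. In this range, the stable complex structure reduces to an almost complex structure extending the one along $Y$. Now apply Eliashberg's existence theorem \cite[Theorem 13.1]{CE}.
\end{proof}

\subsection{Fibrations}\label{ss:fib}
Let $E\to F$ be a fiber bundle over an oriented surface with $2m$-dimensional fibers, and let $\Lambda$ be a $1$-form such that $\rd\Lambda$ is symplectic on the fibers. The \emph{curvature} $R_\Lambda$ is the restriction of $\rd\Lambda$ to the horizontal distribution, that is, the $\rd\Lambda$-orthogonal complement of the fibers. We view it as a function on $E$ times an area form on $F$. If $R_\Lambda>0$, then $\rd\Lambda$ is symplectic.

For $\Lambda=\lambda+H_1\rd x+H_2\rd y$ on $\widehat V\times F$, expanding $(\rd\Lambda)^{m+1}$ gives
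\begin{equation}\label{eq:curv}
R_\Lambda=\big(\partial_xH_2-\partial_yH_1+\{H_1,H_2\}\big)\,\rd x\wedge\rd y,
\end{equation}
where our sign convention is $\{f,h\}(\rd\lambda)^m=m\,\rd h\wedge\rd f\wedge(\rd\lambda)^{m-1}$. If $\eta$ is a $1$-form on $F$ and $f$ is constant along horizontal curves, then
\begin{equation}\label{eq:add}
R_{\Lambda+f\eta}=R_\Lambda+f\,\rd\eta .
\end{equation}

From now on, $F$ is the compact surface of genus $3$ with one boundary component. An \emph{admissible fibration} with fiber $V$ is an exact Lefschetz fibration $(E,\lambda_E)\to F$, in the sense of \cite[\S15]{Se2}, which is identified with $(V\times F,\lambda)$ near its entire boundary. We use the following standard facts, see \cite[\S\S15--16]{Se2}.
\begin{itemize}
\item Every relation $[a_1,b_1][a_2,b_2][a_3,b_3]=\tau_{L_1}\cdots\tau_{L_s}$ in $\Mod(V)$, with $s\ge0$ and $L_i$ exact Lagrangian spheres, comes from an admissible fibration with vanishing cycles $L_i$.
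\item If $\rd\eta>0$ on $F$, then $\rd(\lambda_E+T\eta)$ is symplectic for $T\gg0$.
\item If moreover $\eta$ is a Liouville form on a disk $D\subset F$, then for $T\gg0$ the part of $E$ over $D$ is a Liouville domain with corners. Its boundary is the open book given by the vanishing cycles over $D$.
\end{itemize}

\section{Products with closed surfaces}\label{s3}
Let $(V,\lambda)$ be a Liouville domain of dimension $2m$, with $V=\{r\le1\}\subset\widehat V$. By a function of $r$ we mean one that is constant on $V$.

\begin{lemma}\label{lem:bracket}
Let $u$ be a function of $r$, and let $(\varphi_1,\ldots,\varphi_N):\widehat V\to\R^N$ be an immersion. Set $\psi_j=\frac1m\langle u\lambda,\rd\varphi_j\rangle$, using the induced metric. Then
$$\sum_j\{\varphi_j,\psi_j\}=K,\qquad\text{where } K:=u+ru'/m.$$
\end{lemma}
\begin{proof}
We have $\sum\psi_j\rd\varphi_j=u\lambda/m$. Therefore
\[\sum_j\{\varphi_j,\psi_j\}(\rd\lambda)^m=\rd(u\lambda)\wedge(\rd\lambda)^{m-1}=K(\rd\lambda)^m.\qedhere\]
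\end{proof}

Let $\Sigma'$ be a compact connected surface of genus at least $N$, and let $\nu$ be a $2$-form of integral $1$ supported in its interior. Choose $N$ disjoint one-holed tori in the interior of $\Sigma'$, and closed $1$-forms $a_j,b_j$ supported in the $j$th torus with $\int a_j\wedge b_j=1$. Choose $c_j$, supported in the interior of $\Sigma'$, with $\rd c_j=\nu-a_j\wedge b_j$. Put
\begin{equation}\label{eq:A}
A_\eps=\eps\sum_j(\varphi_ja_j+\psi_jb_j)+\eps^2\sum_j\{\varphi_j,\psi_j\}c_j .
\end{equation}
In \eqref{eq:curv}, the derivative terms contribute $\eps^2\sum\{\varphi_j,\psi_j\}(\nu-a_j\wedge b_j)$. As the tori are disjoint, the bracket term contributes $\eps^2\sum\{\varphi_j,\psi_j\}a_j\wedge b_j+O(\eps^3)$. Hence
\begin{equation}\label{eq:curvA}
R_{\lambda+A_\eps}=\eps^2K\nu+O(\eps^3).
\end{equation}

Theorem \ref{thm:product} is the case $E=V\times F$ of the following.

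\begin{proposition}\label{prop:closing}
Let $\Gamma$ be a contact manifold of dimension $2m-1$, and $\Sigma=F\cup\Sigma'$ a closed surface of genus at least $4m+3$. There is a contact structure $\xi\cong\xi_\Gamma\oplus T\Sigma$ on $\Gamma\times\Sigma$ with the following property. For every exact filling $V$ of $\Gamma$ and every admissible fibration $E$ with fiber $V$, the manifold $X=E\cup(V\times\Sigma')$ is an exact filling of $(\Gamma\times\Sigma,\xi)$. Given a disk $D$ in the interior of $F$, we can arrange that $X$ contains the Liouville domain $E|_D$ of \S\ref{ss:fib} as an exact subdomain.
\end{proposition}
\begin{proof}
We first fix data that do not depend on $V$. These are a contact form $\alpha$ on $\Gamma$, an immersion $h:\Gamma\to S^{4m-1}$, and a nondecreasing function $u$ with $u=1$ for $r\le1$ and $u=r$ for $r\ge2$. Then $K=u+ru'/m$ is positive, and $K=1$ for $r\le1$. We also fix the forms $\nu,a_j,b_j,c_j$ on $\Sigma'$ with $N=4m$, an area form $\mu$ on $\Sigma$ of integral $1$, and a $1$-form $\eta$ with $\rd\eta=\mu-\nu$. We may assume that $\eta$ is a Liouville form on $D$, since any two such disks are isotopic.

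Given $V$, we may assume that $\lambda=r\alpha$ on $\{r\ge1\}=[1,\infty)\times\Gamma$. The map $rh$ is an immersion of $\{r\ge2\}$ into $\R^{4m}$, and by general position it extends to an immersion $\varphi$ of $\widehat V$. Define $\psi_j$ by Lemma \ref{lem:bracket}, and consider
$$\Lambda=\lambda+A_\eps+\eps^2K\eta\qquad\text{on }\widehat V\times\Sigma .$$
By \eqref{eq:curv} and \eqref{eq:curvA}, we have $R_\Lambda=\eps^2K\mu+O(\eps^3)$. For $r\ge2$, the functions $\varphi_j$, $\psi_j$ and $K$ are homogeneous of degree one in $r$, and so are their brackets. Hence the error is bounded by a constant times $\eps^3K\mu$ on all of $\widehat V\times\Sigma$, and $\rd\Lambda$ is symplectic for small $\eps$.

For $r\ge2$ we have $\Lambda=r\alpha_\eps$, where the $1$-form $\alpha_\eps$ on $\Gamma\times\Sigma$ depends only on $\eps$ and the fixed data. The same estimate shows that $\alpha_\eps$ is contact for all $\eps$ in an interval $(0,\eps_0]$ that is independent of $V$. By Gray's theorem these forms define a single contact structure $\xi$ up to isotopy, so it does not matter that the permissible size of $\eps$ depends on $V$. The splitting of $\xi$ is given by the vertical and horizontal distributions.

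It remains to insert $E$. On $V\times F$ we have $\Lambda=\lambda+\eps^2\eta$. Let $V_t\subset V$ be the image of $V$ under the Liouville flow for time $-t$. Then
$$(V_t\times F,\Lambda)\cong\big(V\times F,\;e^{-t}(\lambda+T\eta)\big),\qquad T=e^t\eps^2.$$
For $t\gg0$, we replace this piece by $\big(E,e^{-t}(\lambda_E+T\eta)\big)$. The last claim follows from \S\ref{ss:fib}.
\end{proof}

\begin{proposition}\label{prop:group}
Let $\Gamma$ be $S^1$ or a connected contact manifold satisfying (U2). Then $\Gamma\times\Sigma$ satisfies (U2).
\end{proposition}
\begin{proof}
In the second case we use $\bar\pi(V\times\Sigma)=\bar\pi(V)$.

Let $\Gamma=S^1$ and let $G$ be finitely presented. Then $G$ is the fundamental group of a closed oriented $4$-manifold, which has a trisection \cite{GK}. Thus there are a closed surface $S$ and three cut systems on $S$ such that $G$ is the quotient of $\pi_1(S)$ by all of their curves. Let $V$ be the complement in $S$ of a small disk that misses these curves, and let $a_i\in\Mod(V)$ be the product of the Dehn twists along the $i$th system.

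Apply Proposition \ref{prop:closing} to the bundle given by the relation $[a_1,1][a_2,1][a_3,1]=1$. The resulting bundle $X\to\Sigma$ has a section in its boundary. So $\bar\pi(X)$ is the quotient of $\pi_1(S)$ by the elements $a_i(x)x^{-1}$. Each of these elements is a product of conjugates of the curves and their inverses. Conversely, let $c$ be a curve in the $i$th system. The complement of that system is connected, so there is a based loop $x$ that crosses $c$ once and misses the other curves of the system. Then $a_i(x)x^{-1}$ is conjugate to $c^{\pm1}$. Hence $\bar\pi(X)=G$.
\end{proof}

\section{Dehn twists and commutators}\label{s4}
To prove (U1), we extend a given Lefschetz fibration over the disk to an admissible fibration. This requires enlarging the fiber and adding singular fibers.

\subsection{Dehn twists are stably torsion}
In this subsection, $V$ is a Weinstein domain of dimension $2m\ge4$. An \emph{enlargement} of $V$ is obtained by attaching Weinstein handles, where $0$-handles are allowed. Let $A(V)$ be the quotient of $\Mod(V)$ by the elements that lie in the commutator subgroup of $\Mod(V')$ for some enlargement $V'$.

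By Theorem \ref{thm:Laz}(2), any two enlargements have a common enlargement. Hence $A(V)$ is a well-defined abelian group, and every enlargement induces an injection $A(V)\to A(V')$. Let $U=D^*S^m$, with its Dehn twist $\tau_0$.

\begin{lemma}\label{lem:conj}
If $L\subset V$ has a dual disk, then $\tau_L=\tau_0$ in $A(V\sqcup U)$.
\end{lemma}
\begin{proof}
We first show that twists along two spheres $L,S$ that meet transversely in one point are conjugate, whatever their parametrizations. The spheres $\tau_L(S)$ and $\tau_S^{-1}(L)$ are Hamiltonian isotopic \cite[Appendix]{Se1}, so $\tau_S\tau_L$ takes $S$ to $L$ up to isotopy. It remains to compare different parametrizations of $L$. Up to isotopy and $O(m+1)$, which do not affect the twist, two of them differ by a diffeomorphism supported in a disk.

The sphere $\tau_S(L)$ is isotopic, by a Hamiltonian isotopy supported near $S$, to a Lagrangian surgery $L'$ of $L$ and $S$. The sphere $L'$ contains all of $S$ except a small ball around the intersection point. Let $e$ be a diffeomorphism of $S$ supported in a disk in $L'\cap S$, and let $\tilde e$ be its cotangent lift. Then $\tau_S'=\tilde e\tau_S\tilde e^{-1}$ is compactly supported. The map $\tilde e$ fixes $L$ near $S$, preserves $L'$, and acts on $L'$ by $e$. So $\tau_S^{-1}\tau_S'$ takes $L$ to itself up to isotopy and changes its parametrization by $e$. As $e$ is arbitrary, the claim follows.

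Now attach a handle along the boundary of the dual disk. This creates a sphere $S$ that meets $L$ once, and the cocore is a dual disk for $S$. Join this cocore to a cotangent fiber of $U$ by a Lagrangian band inside a Weinstein $1$-handle, and attach a handle along the boundary of the resulting disk. We obtain a sphere that meets $S$ once and the zero section of $U$ once. Thus $\tau_L$ and $\tau_0$ are conjugate in this enlargement.
\end{proof}

\begin{proposition}\label{prop:torsion}
The twist $\tau_0$ has finite order in $A(U)$.
\end{proposition}
\begin{proof}
Suppose not. Then $\tau_0$ has infinite order in every $A(V\sqcup U)$. Say that an open book $(V,\phi)$ has \emph{degree} $d$ if $\phi=\tau_0^d$ in $A(V\sqcup U)$. The degree is unique if it exists, and in that case we set
$$e(V,\phi)=\chi(V)+(-1)^{m+1}d .$$
Conjugations and Weinstein homotopies change neither the existence nor the value of $e$. By Lemma \ref{lem:conj} and the injectivity noted above, a positive stabilization of $(V,\phi)$ has degree $d+1$ if and only if $(V,\phi)$ has degree $d$. It changes $\chi(V)$ by $(-1)^m$, so it preserves $e$.

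By Theorem \ref{thm:BHH}(2), $e$ is therefore an invariant of the contact manifold whenever it is defined. By Theorem \ref{thm:BHH}(1) and Lemma \ref{lem:conj}, the boundary of a Weinstein domain $W^{2m+2}$ has $e=\chi(W)$. This contradicts Theorem \ref{thm:Laz}(3).
\end{proof}

\subsection{Bounding the number of commutators}
\begin{lemma}\label{lem:displace}
Let $V$ be a connected Weinstein domain and $k\ge2$. There are a Liouville domain $V'$, disjoint exact embeddings $\iota_1,\ldots,\iota_k:V\to V'$, and a representative $s$ of an element of $\Mod(V')$, with $s\circ\iota_j=\iota_{j+1}$ for $j<k$.
\end{lemma}
\begin{proof}
For surfaces, only the smooth mapping class of $s$ matters, and the statement is clear. In higher dimensions, take an exact Lefschetz fibration $(E,\lambda_E)\to\C$ with compact fibers, trivial near the horizontal boundary, whose critical values lie in the interior of the unit disk $\Delta$. By Theorem \ref{thm:BHH}(1), we can choose it so that $(E|_\Delta,\lambda_E+T\beta)$ is deformation equivalent to $V$ for $T\gg0$. Here $\beta$ is the radial Liouville form on $\C$.

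Choose a $k$-fold branched covering $q:\C\to\C$, invariant under rotation by $2\pi/k$, with the following properties:
\begin{itemize}
\item $q(z)=z^k$ for large $|z|$;
\item the only critical point is $0$, and $q(0)\notin\Delta$;
\item $q$ is area preserving near each of the $k$ components of $q^{-1}(\Delta)$.
\end{itemize}
Such a map is obtained from $z^k+2\kappa(|z|)$, with $\kappa$ a slowly varying cutoff function, by precomposing with an equivariant compactly supported diffeomorphism.

The maps $q_t(z)=e^{it}q(e^{-it/k}z)$, $t\in\R/2\pi\Z$, form a loop that is constant for large $|z|$. Let $E_t$ be the part of $q_t^*E$ over a large disk, with the pullback of $\lambda_E$ plus $T\beta$. For $T\gg0$, this is a loop of Liouville domains that is constant near the boundary. Each $E_t$ contains $k$ disjoint exact copies of $E|_\Delta$, one over each component of $q_t^{-1}(\Delta)$, and the loop permutes them cyclically. We shrink the copies slightly so that they lie in the interior.

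Moser's argument gives exact symplectomorphisms $E_0\to E_t$ that are the identity near the boundary. An isotopy of exact embeddings extends to a Hamiltonian isotopy, so we can make these maps respect the $k$ copies. Take $V'=E_0$, and let $s$ be the map at $t=2\pi$.
\end{proof}

\begin{proposition}\label{prop:comm}
Let $(V,Q)$ be an open book as in Theorem \ref{thm:BHH}(1), with $Q=\tau_{L_1}\cdots\tau_{L_s}$. There are a Liouville domain $V_2\supset V$ and a possibly empty product $Q'$ of positive Dehn twists such that $QQ'$ is a product of two commutators in $\Mod(V_2)$.
\end{proposition}
\begin{proof}
We first find a connected Weinstein domain $V_1\supset V$ and a word $Q'$ such that $w=QQ'$ is a product of commutators in $\Mod(V_1)$. If $V$ is a surface, we take $V_1$ of genus at least $3$ with connected boundary. Its mapping class group is perfect, so $Q'$ can be empty. In higher dimensions, let $d$ be the order of $\tau_0$ from Proposition \ref{prop:torsion}, and take $Q'=\prod\tau_{L_i}^{d-1}$. By Lemma \ref{lem:conj}, $w$ is trivial in $A(V)$, which provides $V_1$.

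Write $w=c_1\cdots c_h$ with $c_j=[x_j,y_j]$. We now use an argument of Burago, Ivanov and Polterovich \cite{BIP}. Apply Lemma \ref{lem:displace} to $V_1$ with $k=h+1$, and call the result $V_2$. For $x\in\Mod(V_1)$, write $x^{(j)}=s^jxs^{-j}$. Elements with different superscripts $0\le j\le h$ commute. Hence
$$c=\prod_{j=1}^hc_j^{(j)}=\Big[\prod_{j=1}^h x_j^{(j)},\ \prod_{j=1}^h y_j^{(j)}\Big]$$
is a single commutator. For $z=\prod_{j=0}^{h-1}(c_{j+1}\cdots c_h)^{(j)}$, we compute $zsz^{-1}s^{-1}=wc^{-1}$. Thus $w=[z,s]\,c$.
\end{proof}

\begin{theorem}\label{thm:step}
Let $\Gamma$ be $S^1$ or a universal contact manifold, of dimension $2n-3$, and let $\Sigma$ have genus at least $4n-1$. Then $\Gamma\times\Sigma$, with the contact structure of Proposition \ref{prop:closing}, is universal.
\end{theorem}
\begin{proof}
Property (U2) is Proposition \ref{prop:group}. For (U1), by Theorems \ref{thm:Laz}(1) and \ref{thm:BHH}(1), it suffices to consider a manifold $Y$ supported by an open book $(V,Q)$ as in Proposition \ref{prop:comm}.

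Since $\partial V_2\preceq\Gamma$, the domain $V_2$ lies in an exact filling $V_3$ of $\Gamma$. The relation of Proposition \ref{prop:comm} holds in $\Mod(V_3)$. It gives an admissible fibration $E$ with fiber $V_3$, whose restriction to a disk contains the Lefschetz fibration with fiber $V$ and monodromy $Q$. By Proposition \ref{prop:closing}, the total space of the latter is an exact subdomain of an exact filling of $\Gamma\times\Sigma$. Its boundary is $Y$, and its complement is the required cobordism.
\end{proof}

In particular, $S^1\times\Sigma^{n-1}$ carries a universal contact structure for all $n\ge2$, whenever $\Sigma$ has genus at least $4n-1$.

\section{Proof of Theorem \ref{thm:main}}\label{s5}
\subsection{A Liouville structure on a line bundle}
Let $k\ge2$ and $\kappa\ge1$ be integers. Let $\Sigma_0$ be a closed surface of genus at least $4k$, and let $L\to M=\Sigma_0^k$ be a Hermitian line bundle of degree $-\kappa$ on each factor. We write $z$ for the fiber coordinate and $r=|z|^2/2$. If $\alpha$ is a unitary connection form with $\rd\alpha$ symplectic on $M$, then $r\alpha$ is a Liouville form away from the zero section. We modify it on a compact set so as to make it nondegenerate everywhere.

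\begin{proposition}\label{prop:bundle}
There is a $1$-form $\Lambda$ on $L$ with the following properties.
\begin{enumerate}
\item The form $\rd\Lambda$ is symplectic, $TL\cong L\oplus TM$ as complex bundles, and $\Lambda=r\alpha$ outside a compact set, for a connection $\alpha$ as above.
\item A closed neighborhood of one fiber is identified with a subset of $\C_z\times\C^k_w$ that contains a ball around $0$ and the cone $\{|w|^2\le\kappa|z|^2/4\}$. Under this identification, $\Lambda$ is the radial Liouville form and the zero section is $\{z=0\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Give $S^2$ an area form $\sigma$ of total area $2\pi\kappa$. Fix a disk $\Delta=\{\rho\le\kappa/2\}\subset S^2$ on which $\sigma=\rd\rho\wedge\rd\vartheta$. Write $\Sigma_0$ as the union of a disk and a subsurface $\Sigma'$. Let $p:\Sigma_0\to S^2$ be a map of degree one with $p^*\sigma\ge0$, which is constant near $\Sigma'$ and identifies a disk in $\Sigma_0$ with $\Delta$.

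Let $L_j\to\Sigma_0^j\times(S^2)^{k-j}$ be the line bundle of degree $-\kappa$ on each factor. We construct forms $\Lambda_j$ on $L_j$, by induction on $j$, such that:
\begin{enumerate}
\item[(a)] $\Lambda_j=r\alpha_j$ outside a compact set, where $\rd\alpha_j$ is a sum of area forms on the factors, equal to $\sigma$ on the spherical factors;
\item[(b)] $\rd\Lambda_j$ is symplectic on the fibers of $L_j\to(S^2)^{k-j}$;
\item[(c)] over $\Delta^k$ we have $\Lambda_j=r\,\rd\theta+\sum h_i(r)\rho_i\,\rd\vartheta_i$, where $h_i\ge r/2$ for all $i$, $h_i>0$ for $i\le j$, and $h_i=r$ for $i>j$.
\end{enumerate}
We start with $\Lambda_0=r\alpha_0$. Given $\Lambda_j$, a dilation of the fibers allows us to assume that (a) holds for $r\ge1$. Pull $\Lambda_j$ back by $p$ in the $(j+1)$st factor. We obtain a family of fibrations over $\Sigma_0$, parametrized by $b\in(S^2)^{k-j-1}$, whose fibers are Liouville manifolds $(\widehat V_b,\lambda_b)$ of dimension $2m=2j+2$. Over $\Sigma'$ these fibrations are products. Their curvature $R$ equals $r\,p^*\sigma$ for $r\ge1$, where $r$ is constant along horizontal curves, and it is bounded for $r\le1$.

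Choose a compactly supported function $u(r)$ with $u=1$ for $r\le1$. Write $K=u+ru'/m$ as $f_+-f_-$, where $f_+(r)>0$ equals $1$ for $r\le1$ and equals $r$ for large $r$. Then $f_-=0$ for $r\le1$, and $|f_-|\le Cr$ for some constant $C$.

The union of the $\widehat V_b$ is a manifold of dimension $2k$, so it immerses in $\R^{4k}$. Applying Lemma \ref{lem:bracket} in each fiber gives functions $\varphi_l,\psi_l$ that depend smoothly on $b$. The $\psi_l$ have compact support, and we cut off the $\varphi_l$ away from the support of $u$, which does not change the brackets. Define $A_\eps$ by \eqref{eq:A}.

Let $\mu$ be an area form on $\Sigma_0$ of integral $1$, proportional to $\sigma$ on $\Delta$, and let $\bar\sigma=p^*\sigma/2\pi\kappa$. Choose $\eta_\pm$ with $\rd\eta_+=\mu-\nu$ and $\rd\eta_-=\bar\sigma-\nu$, both constant multiples of $\rho\,\rd\vartheta$ on $\Delta$. We add the form
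\begin{equation}\label{eq:corr}
A_\eps+\eps^2(f_+\eta_+-f_-\eta_-).
\end{equation}
By \eqref{eq:add} and \eqref{eq:curvA}, the new curvature is
$$\eps^2f_+\mu+O(\eps^3)\quad\text{over }\Sigma',\qquad\qquad R+\eps^2(f_+\mu-f_-\bar\sigma)\quad\text{elsewhere}.$$
The error term has compact support. So for small $\eps$, the curvature is positive over $\Sigma'$ and on $\{r\ge1\}$. Fix such an $\eps$.

To treat the region $\{r\le1\}$, we rescale. Let $\Phi_t$ be the fiberwise Liouville flow for time $\log t$, with $t\ge1$. In \eqref{eq:corr}, replace each of the functions $f=\varphi_l,\psi_l,f_\pm$ by $t\,f\circ\Phi_t^{-1}$. Over $\Sigma'$, this changes the total form by a diffeomorphism and a constant factor, so the curvature stays positive there. The bound $|f_-|\le Cr$ is unchanged, so the curvature also stays positive for $r\ge1$. For $r\le1$, away from $\Sigma'$, it is now $R+\eps^2t\mu$, which is positive for $t\gg0$.

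This defines $\Lambda_{j+1}$ and proves (b). For large $r$, the added form is $\eps^2r(\eta_+-\eta_-)$, which gives (a). Over $\Delta$ we have $A_\eps=0$, and (c) follows, provided that $\eps$ was chosen small enough.

Set $\Lambda=\Lambda_k$. At each stage, the new tangent bundle is the symplectic sum of the previous one and $T\Sigma_0$, which gives (1). For (2), let $x_i$ be the complex coordinate on $\Delta$ with $\rho_i=|x_i|^2/2$, and put $w_i=\sqrt{h_i(r)}\,x_i$. By (c), this identifies $L|_{\Delta^k}$ with $\{|w_i|^2\le\kappa h_i(r)\text{ for all }i\}$, and $\Lambda$ with the radial form.
\end{proof}

\subsection{Removing the first Chern class}
\begin{proposition}\label{prop:handle}
Let $n\ge3$. Let $Y=S^{2n-3}\times S^2$ carry a contact structure whose stable complex structure extends over $D^{2n-2}\times S^2$, and whose first Chern class is $d\ge2$ times a generator. There is an exact cobordism $C$ from $Y$ to a connected contact manifold $(Y_1,\xi_1)$, such that $\xi_1$ is stably trivial and $\pi_1(Y_1)\to\pi_1(C)$ is surjective.
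\end{proposition}
\begin{proof}
\emph{The attaching sphere.} Orient $S=S^{2n-3}\times\{pt\}$ so that $c_1(Y)=d\cdot\PD[S]$. Along $S$ we have two almost contact structures: that of $Y$, and $\xi_{\rm std}\oplus\C$. Both extend stably over $D^{2n-2}$. They are therefore homotopic, as $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected. By Theorem \ref{thm:CPP}, after an isotopy $S$ is a contact submanifold, with the chosen orientation, that is contactomorphic to the standard sphere. Its normal bundle is trivial, so for some $\delta>0$ it has a neighborhood contactomorphic to
$$N_\delta=\{(z,w)\in S^{2n-1}\subset \C\times\C^{n-1}\ :\ |z|<\delta|w|\}.$$

\emph{The handle.} Apply Proposition \ref{prop:bundle} with $k=n-1$. We take $\kappa\ge16/\delta^2$ to be a large multiple of $2\cdot n!$, and we define the genus $g_0$ of $\Sigma_0$ by
\begin{equation}\label{eq:genus}
2g_0-2=\kappa(d-1).
\end{equation}
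Let $B\subset L$ be a small round ball around $0$ in the chart of Proposition \ref{prop:bundle}(2), and identify $\partial B$ with $S^{2n-1}$. The cone over $S^{2n-1}\setminus N_{\delta/2}$ lies in this chart. So $L\setminus\operatorname{int}B$ contains the positive symplectization of $S^{2n-1}\setminus N_{\delta/2}$ as a closed subset.

Choose a contact form on $Y$ that agrees with that of $\partial B$ on $N_\delta$, after shrinking $\delta$ beforehand if necessary. Remove the part of this symplectization that lies over $S^{2n-1}\setminus N_\delta$. Glue in the positive symplectization of $Y\setminus\overline{N_{\delta/2}}$, along the common part over $N_\delta\setminus\overline{N_{\delta/2}}$. The result is an exact symplectic manifold with concave boundary $Y$ and a cylindrical positive end. Truncating this end gives $C$.

Let $M^\circ$ be $M$ minus an open ball. Smoothly, $C$ is obtained from $Y\times[0,1]$ by attaching the disk bundle $H$ of $L|_{M^\circ}$ along $S\times D^2$. Thus
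\begin{equation}\label{eq:Y1}
Y_1=(S^{2n-3}\times D^2)\ \cup_{S^{2n-3}\times S^1}\ P,
\end{equation}
where $P$ is the unit circle bundle of $L|_{M^\circ}$. Up to homotopy, $C$ is obtained from $Y_1$ by attaching $H$ along $P$, which only adds cells of dimension at least $2$. So $\pi_1(Y_1)\to\pi_1(C)$ is surjective.

\emph{The first Chern class.} The zero section $M^\circ$, together with $S\times[0,1]$, forms a co-oriented submanifold $M'\subset C$ of codimension two that is disjoint from $Y_1$. By \eqref{eq:genus}, on each factor $\Sigma_0$ the bundle $TM\oplus L$ has degree $2-2g_0-\kappa=-d\kappa$. Hence $c_1(C)$ and $d\cdot\PD[M']$ agree on $H$, and they also agree on $Y$. Since $H^1(S\times D^2)=0$, they are equal. Therefore $c_1(\xi_1)=0$.

\emph{The stable class.} Let $z_i\in K(M)$ be the reduced class of the line bundle of degree one on the $i$th factor, and put $y_i=\kappa z_i$. We have $y_i^2=0$, and
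$$TM-k=-(d-1)\sum y_i,\qquad L=\prod(1-y_i).$$
The group $K(M)$ is torsion free, and
$$\sum y_i=-\log L=\sum_{j=1}^{k}(-1)^j\frac{(L-1)^j}{j}.$$
As $L-1$ is divisible by $n!$, this class lies in the ideal generated by $L-1$. Since $L$ is trivial on $P$, the bundle $\xi_1$ is stably trivial on $P$. It is also stably trivial on $S^{2n-3}\times D^2$, because $\widetilde K(S^{2n-3})=0$.

By \eqref{eq:Y1} and the Mayer--Vietoris sequence, the reduced class of $\xi_1$ comes from
$$K^{-1}(S^{2n-3}\times S^1)=K^{-1}(S^{2n-3})\oplus K^{-1}(S^1).$$
The first summand extends over $S^{2n-3}\times D^2$, so it maps to zero. The second summand maps to reduced classes of line bundles. As $c_1(\xi_1)=0$, the bundle $\xi_1$ is stably trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show by induction on $n\ge2$ that there is a universal contact manifold $\Gamma_n$ of dimension $2n-1$ whose contact structure is stably trivial.

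For $n=2$, start with the universal manifold $S^1\times\Sigma$ of Theorem \ref{thm:step}, and choose a supporting open book with connected binding and pages of genus $h$. The group ${\rm Sp}(2h,\Z)$ is generated as a monoid by the positive twists along nonseparating curves. So, after Legendrian surgeries along such curves, we can assume that the monodromy acts on homology like that of a connected sum of $h$ trefoils. The result $\Gamma_2$ is an integral homology sphere, so its contact structure is a trivial bundle. It is universal by Lemma \ref{lem:inherit}.

Given $\Gamma_n$, a stable trivialization of the contact structure makes it a framed manifold. The framed bordism group in degree $2n-1$ is finite. After taking a connected sum of copies, which preserves universality, we may assume that $\Gamma_n$ is a framed boundary.

Now let $n\ge3$, and let $\Sigma$ have genus $g=4n-1$. By Theorem \ref{thm:step}, $\Gamma_{n-1}\times\Sigma$ is universal, and its contact structure is stably isomorphic to $T\Sigma$. Let $\mathcal B=S^2$, with the line bundle of degree $2-2g$. A map $\Sigma\to S^2$ of degree one gives $\Gamma_{n-1}\times\Sigma$ a $\mathcal B$-structure, which bounds because $\Gamma_{n-1}$ is a framed boundary. The $\mathcal B$-manifold $S^{2n-3}\times S^2=\partial(D^{2n-2}\times S^2)$ also bounds, and its projection to $S^2$ is $(n-1)$-connected.

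Lemma \ref{lem:surgery} gives a Weinstein cobordism from $\Gamma_{n-1}\times\Sigma$ to a contact structure on $S^{2n-3}\times S^2$. This structure satisfies the hypothesis of Proposition \ref{prop:handle} with $d=2g-2$. Let $\Gamma_n$ be the resulting manifold $Y_1$. It is universal by Lemma \ref{lem:inherit}, which completes the induction.

Finally, for $n\ge3$, we apply Lemma \ref{lem:surgery}, with $\mathcal B$ a point, to the framed boundary $\Gamma_n$. We obtain a Weinstein cobordism to a contact structure $\xi_u$ on $S^{2n-1}$, which is universal by Lemma \ref{lem:inherit}. Since $\bar\pi(X)=\pi_1(X)$ for every filling $X$ of a sphere, this proves the theorem.
\end{proof}

\begin{remark}
The proof also gives a universal contact structure on an integral homology $3$-sphere. Theorem \ref{thm:BHH} and Theorem \ref{thm:Laz} are used only for (U1). In particular, Theorem \ref{thm:main}(1) does not depend on them.
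\end{remark}

\section{Applications}\label{s6}
\begin{proof}[Proof of Corollary \ref{cor:form}]
For (1), let $S$ be a surface of genus $b$ with one boundary component, and let $\Sigma$ have genus $4n-1$. Applying Theorem \ref{thm:product} repeatedly, we see that $W=S\times\Sigma^{n-1}$ is a Liouville domain. For $1\le j\le2n-1$, the subspaces
$$H_1(S;\Q)\otimes H_{j-1}(\Sigma^{n-1};\Q)\qquad\text{and}\qquad H_1(S;\Q)\otimes H_{2n-1-j}(\Sigma^{n-1};\Q)$$
of $H_*(W;\Q)$ are perfectly paired by the intersection product, and have dimension at least $2b$. By Theorem \ref{thm:main}(2), $W$ embeds in an exact filling $X$, and the embedding preserves intersection numbers.

For (2), every such form is the intersection form of a parallelizable manifold obtained by attaching $n$-handles to a ball. This manifold carries a Weinstein structure by \cite[Theorem 13.1]{CE}, so it embeds in an exact filling $X$. Being unimodular, its form splits off from $H_n(X;\Z)/\text{torsion}$ as an orthogonal summand.
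\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
Take the contact connected sum of $\partial W$ with $(S^{2n-1},\xi_u)$. The boundary connected sum of $W$ with $S^{2n-1}\times[0,1]$ is an exact cobordism from $(S^{2n-1},\xi_u)$ to this manifold, which is therefore a greatest element. If $X$ is an exact filling of $(S^{2n-1},\xi_u)$ with $\pi_1(X)=G$, then $W\natural X$ is an exact filling with fundamental group $\pi_1(W)*G$.
\end{proof}

\begin{thebibliography}{MNW}
\bibitem[AO]{AO} A.~Akhmedov and B.~Ozbagci, \emph{Exotic Stein fillings with arbitrary fundamental group}, Geom. Dedicata 195 (2018).
\bibitem[BGZ]{BGZ} K.~Barth, H.~Geiges and K.~Zehmisch, \emph{The diffeomorphism type of symplectic fillings}, J. Symplectic Geom. 17 (2019).
\bibitem[BV]{BV} R.~\.I.~Baykur and J.~Van Horn-Morris, \emph{Families of contact 3-manifolds with arbitrarily large Stein fillings}, J. Differential Geom. 101 (2015).
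\bibitem[Bo]{Bo} F.~Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. (2002).
\bibitem[BCS]{BCS} J.~Bowden, D.~Crowley and A.~Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions I}, Proc. Lond. Math. Soc. 109 (2014).
\bibitem[BHH]{BHH} J.~Breen, K.~Honda and Y.~Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.
\bibitem[BIP]{BIP} D.~Burago, S.~Ivanov and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).
\bibitem[CPP]{CPP} R.~Casals, D.~Pancholi and F.~Presas, \emph{The Legendrian Whitney trick}, Geom. Topol. 25 (2021).
\bibitem[CE]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.
\bibitem[CoE]{CoE} J.~Conway and J.~Etnyre, \emph{Contact surgery and symplectic caps}, arXiv:1811.00387.
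\bibitem[EH]{EH} J.~Etnyre and K.~Honda, \emph{On symplectic cobordisms}, Math. Ann. 323 (2002).
\bibitem[GK]{GK} D.~Gay and R.~Kirby, \emph{Trisecting 4-manifolds}, Geom. Topol. 20 (2016).
\bibitem[GZ]{GZ} H.~Geiges and K.~Zehmisch, \emph{Symplectic fillings of unit cotangent bundles of hyperbolic surfaces}.
\bibitem[GP]{GP} E.~Giroux and J.~Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).
\bibitem[Gr]{Gr} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).
\bibitem[La1]{La1} O.~Lazarev, \emph{Contact manifolds with flexible fillings}, Geom. Funct. Anal. 30 (2020).
\bibitem[La2]{La2} O.~Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020).
\bibitem[Le]{Le} E.~Lerman, \emph{Contact fiber bundles}, J. Geom. Phys. 49 (2004).
\bibitem[MNW]{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013).
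\bibitem[McD]{McD} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).
\bibitem[MZ]{MZ} A.~Moreno and Z.~Zhou, \emph{A landscape of contact manifolds via rational SFT}, arXiv:2012.04182.
\bibitem[Oba]{Oba} T.~Oba, \emph{Higher-dimensional contact manifolds with infinitely many Stein fillings}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem[Se1]{Se1} P.~Seidel, \emph{Lagrangian two-spheres can be symplectically knotted}, J. Differential Geom. 52 (1999).
\bibitem[Se2]{Se2} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.
\bibitem[We]{We} A.~Weinstein, \emph{Fat bundles and symplectic manifolds}, Adv. Math. 37 (1980).
\bibitem[Zh1]{Zh1} Z.~Zhou, \emph{On the intersection form of fillings}, arXiv:2208.07018.
\bibitem[Zh2]{Zh2} Z.~Zhou, \emph{A note on contact manifolds with infinite fillings}.
\end{thebibliography}
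\end{document}
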